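\documentclass[12pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\KK{\mathbb{K}}
\def\FF{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sub}{\mathcal{S}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\BLP}{\mathrm{BLP}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\image}{Im}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}

\title{Exact fractional subspace packing in polynomial time and the complexity of Brascamp--Lieb polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study fractional subspace packing, a semi-infinite LP with one inequality for each vector subspace of $\KK^n$.
Hirai (2026) gave an additive FPTAS for its dual, counting each field operation as one step.
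We show that, in the same model and over any field, both LPs can be solved exactly in deterministic strongly polynomial time.
The proof is a capacity scaling algorithm for a vector-space analogue of the minimum cut problem.
As applications, we obtain strongly polynomial algorithms in this model for Brascamp--Lieb polytopes and for semistability of quiver representations.
We also determine the bit complexity over $\QQ$.
Membership in Brascamp--Lieb polytopes is in RP.
Both this problem and the computation of the fractional packing number are polynomial-time equivalent to arithmetic circuit identity testing.
\end{abstract}

\noindent
MSC-classifications: 90C34, 68W40, 68Q17

\section{Introduction}

Let $\KK$ be a field, and let $S_1,\ldots,S_m$ be nonzero vector subspaces of $\KK^n$, each given by a basis.
The subspace packing problem asks for a largest subfamily whose sum is direct.
It contains set packing, linear matroid intersection, and linear matroid parity.
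This paper concerns its LP relaxation and the dual LP, in which $\Sub(\KK^n)$ stands for the lattice of subspaces of $\KK^n$.
\begin{description}
\item[Fractional subspace packing problem:]
\begin{equation}\label{eqn:packing}
\begin{aligned}
\text{Max.}\quad & \sum_{k=1}^m x_k \\
\text{s.t.}\quad & \sum_{k=1}^m x_k \dim (S_k \cap X) \leq \dim X \quad (X \in \Sub(\KK^n)), \quad x \in \RR^m_{\geq 0}.
\end{aligned}
\end{equation}
\item[Fractional hitting subspace problem:]
\begin{equation}\label{eqn:hitting}
\begin{aligned}
\text{Min.}\quad & \sum_{X} \lambda(X) \dim X \\
\text{s.t.}\quad & \sum_{X} \lambda(X) \dim (S_k \cap X) \geq 1 \quad (k =1,\ldots,m),\\
& \lambda: \Sub(\KK^n) \to \RR_{\geq 0} \text{ has finite support}.
\end{aligned}
\end{equation}
\end{description}
Only finitely many distinct inequalities occur in (\ref{eqn:packing}), so the two LPs have a common optimal value $\tau^*$.
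The difficulty is that these inequalities are not known in advance.

The relaxation goes back to Vande Vate~\cite{VandeVate}.
When all $S_k$ have dimension $2$, it is half-integral, and Chang, Llewellyn, and Vande Vate~\cite{CLV} solved it in polynomial time.
For $\KK=\RR$, the face of (\ref{eqn:packing}) on which $\sum_k x_k \dim S_k = n$ is the {\em Brascamp--Lieb polytope (BL-polytope)}~\cite{BCCT,FSG}.
Garg, Gurvits, Oliveira, and Wigderson~\cite{GGOW} decide membership in it in time polynomial in the common denominator of the query point.
Polynomial-time algorithms are known in rank $2$~\cite{HIOS}.
For the related problems of weighted vanishing subspaces~\cite{HamadaHirai} and quiver semistability~\cite{IOS}, the general algorithms are also pseudo-polynomial.

Hirai~\cite{Hirai} recently treated (\ref{eqn:hitting}) for subspaces of arbitrary dimension, in the following model of computation:
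\begin{description}
\item[(A)] An element of $\KK$ occupies one memory cell, and each of $+,-,\times,/$ and the equality test in $\KK$ costs one step.
\end{description}
By horospherically convex optimization on a Euclidean building, he finds a solution of value at most $\tau^*+\epsilon$ in $O(n^5m^3\epsilon^{-2})$ time~\cite[Theorem 1.1]{Hirai}, and the exact value $\tau^*$ in $O(n^{2n+5}m^3)$ time.
The later first-order method of Do\u{g}an, Sakabe, and Walter~\cite{DSW} for moment polytopes also takes a number of steps polynomial in $1/\epsilon$.
In another direction, the preprint~\cite{ModularSFM} announces a strongly polynomial algorithm for minimizing submodular functions on products of modular lattices, extending the case of diamonds.
Separation for (\ref{eqn:packing}) is submodular minimization on $\Sub(\KK^n)$.
A value oracle alone does not suffice on this lattice, since already for $n=2$ one may have to query every line.

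Our main result is an exact polynomial-time algorithm.
\begin{Thm}\label{thm:main}
Assume {\rm (A)}, where $\KK$ is any field.
In deterministic time polynomial in $n$ and $m$, we can compute $\tau^*$, an optimal solution $x$ of (\ref{eqn:packing}), and an optimal solution $\lambda$ of (\ref{eqn:hitting}) whose support is a flag.
\end{Thm}
Weights and capacities can be added, and the number of steps does not depend on them (Theorem~\ref{thm:main_cu}).
The degree of the polynomial is large, so the FPTAS of \cite{Hirai} remains faster when a coarse approximation is enough.

For a fixed finite field, Theorem~\ref{thm:main} is a polynomial-time algorithm in the Turing model.
For $\KK=\QQ$, one would like to drop assumption (A), a question left open in \cite{Hirai}.
The second result shows how far this is possible.
Let EquSLP be the problem of deciding whether an integer given by an arithmetic circuit is zero.
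It is polynomial-time equivalent to polynomial identity testing for arithmetic circuits~\cite{ABKM}.
\begin{Thm}\label{thm:bit}
Let $\KK=\QQ$, and consider the Turing model with all numbers in binary.
\begin{itemize}
\item[(1)] The value $\tau^*$ and an optimal solution of (\ref{eqn:packing}) can be computed in randomized polynomial time with bounded error.
The membership and nonemptiness problems for BL-polytopes are in {\rm RP}.
\item[(2)] Computing $\tau^*$, and each of these two problems for BL-polytopes, is polynomial-time Turing equivalent to {\rm EquSLP}.
\item[(3)] There are instances of size polynomial in $\ell$ for which the support of every optimal solution of (\ref{eqn:hitting}) contains a subspace all of whose bases have bit-length $2^{\Omega(\ell)}$.
\end{itemize}
\end{Thm}
Thus membership in BL-polytopes is not NP-hard unless $\mathrm{NP}\subseteq\mathrm{BPP}$.
We do not put it in P.
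By (2), doing so is the same as derandomizing identity testing, which would imply circuit lower bounds~\cite{KI}.
By (3), Theorem~\ref{thm:main} as stated is false in the Turing model over $\QQ$.

To prove Theorem~\ref{thm:main}, we write the separation problem as a minimum cut problem over the subspaces of a space of dimension $d=3n$.
The known reductions to noncommutative rank (nc-rank) replace a weight $w$ by $w$ copies of a matrix.
We instead read the weights one bit at a time, as in capacity scaling~\cite{Gabow}, and keep a residual network in the form of a block matrix.
Two operations are needed.
{\em Augmentation} either finds a cut of value at most $d^4$ or lowers the value of every cut by exactly one.
It draws on the Wong sequences and blow-ups of nc-rank algorithms~\cite{IQS} and on the transfer matrices of network coding~\cite{KM}.
{\em Compression} shrinks the network to polynomial size while preserving all cut values up to a threshold.
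It is modeled on the sparse connectivity certificates of Nagamochi and Ibaraki~\cite{NI}.
Neither the error $d^4$ nor the compressed size depends on the size of the current network.
Hence the network can be doubled once per bit without growing.

Section~\ref{sec:preliminaries} collects tools from linear algebra and linear programming.
Section~\ref{sec:algorithm} formulates the cut problem, solves it, and deduces Theorem~\ref{thm:main}.
Section~\ref{sec:application} gives the applications to quiver representations and BL-polytopes.
Section~\ref{sec:identity} proves Theorem~\ref{thm:bit}.

\section{Preliminaries}\label{sec:preliminaries}

Let $[n]:=\{1,\ldots,n\}$.
We write $\one_J$ for the characteristic vector of a set $J$, and $\one$ for the all-one vector.
Our algorithms handle two kinds of numbers: elements of $\KK$, and rational {\em numerical data} such as weights.
Neither kind is ever converted into the other.
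An algorithm is {\em strongly polynomial under} (A) if its number of arithmetic operations is polynomial in the dimensions of the input, and its numerical data have polynomial bit-length.

\subsection{Linear algebra}

For a subspace $X\subseteq\KK^d$, let $X^\perp:=\{w\in\KK^d \mid w^\top v=0\ (v\in X)\}$.
Over any field, $\dim X^\perp=d-\dim X$ and $X^{\perp\perp}=X$.
Angle brackets denote linear span, and a {\em flag} is a chain of subspaces.
For every subspace $S$, the function $X\mapsto\dim(S\cap X)$ is supermodular; see \cite[Lemma 2.1]{Hirai}.
We need an algorithmic form of the usual uncrossing argument.

\begin{Lem}\label{lem:uncross}
Let $\lambda:\Sub(\KK^n)\to\QQ_{\geq0}$ have finite support.
In strongly polynomial time under {\rm (A)}, we can compute $\lambda'\geq 0$ supported on a flag such that
\[
\sum_X\lambda'(X)\dim(S\cap X)\geq\sum_X\lambda(X)\dim(S\cap X)\qquad(S\in\Sub(\KK^n)),
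\]
with equality for $S=\KK^n$.
\end{Lem}
\begin{proof}
By inserting the subspaces one at a time, we may assume that $\supp\lambda$ consists of a flag and one more subspace.
Gaussian elimination gives a basis $v_1,\ldots,v_n$ such that every member of $\supp\lambda$ has the form $X_J:=\langle v_j\mid j\in J\rangle$; see \cite[Lemma 2.3]{Hirai}.
Let $p:=\sum_J\lambda(X_J)\one_J$, and renumber the basis so that $p_1\geq\cdots\geq p_n\geq p_{n+1}:=0$.
Define $\lambda'(X_{[i]}):=p_i-p_{i+1}$.
The set function $h(J):=\dim(S\cap X_J)$ is supermodular, so its Lov\'asz extension $\hat h$ is concave and positively homogeneous~\cite{Lovasz}.
The required inequality is $\hat h(p)\geq\sum_J\lambda(X_J)\hat h(\one_J)$.
For $S=\KK^n$, both sides equal $\sum_i p_i$.
This sum and a common denominator of $\lambda$ are preserved by all insertions, which bounds the bit-length.
\end{proof}

\subsection{Linear programming}

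We use the ellipsoid method and the preprocessing of Frank and Tardos.

\begin{Thm}[{\cite[Theorem 6.4.9 and Lemma 6.5.15]{GLS}}]\label{thm:GLS}
Let a nonempty polytope in $\RR^m$ be defined by a system of inequalities, each of bit-length at most a given $\varphi$.
Suppose that an oracle, given $x\in\QQ^m$, returns a violated inequality of the system whenever one exists.
Then, for $c\in\QQ^m$, we can find a maximizer of $c^\top x$ and an optimal dual solution supported on inequalities with linearly independent normals.
The algorithm runs in oracle time polynomial in $m$, $\varphi$, and the bit-length of $c$.
\end{Thm}

\begin{Thm}[{\cite{FT}}]\label{thm:FT}
Given $w\in\QQ^m$ and a positive integer $R$, we can compute in polynomial time a vector $\tilde w\in\ZZ^m$ such that $z^\top\tilde w$ and $z^\top w$ have the same sign for all $z\in\ZZ^m$ with $\|z\|_1\leq R$.
The bit-length of $\tilde w$ and the number of arithmetic operations are polynomial in $m$ and $\log R$.
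\end{Thm}

\section{Formulation and algorithm}\label{sec:algorithm}

\subsection{Formulation}

Let $\FP=\FP(S_1,\ldots,S_m)$ be the feasible region of (\ref{eqn:packing}).
The inequality for $X=S_k$ gives $x_k\leq 1$, so $\FP\subseteq[0,1]^m$.
As in \cite{Hirai}, we allow a weight $c\in\QQ^m$ and a capacity $u\in\QQ^m_{\geq0}$:
\begin{equation}\label{eqn:weighted}
\text{Max.}\quad c^\top x\qquad\text{s.t.}\quad x\in\FP,\ x\leq u.
\end{equation}
The dual LP, in a finitely supported $\lambda\geq0$ and $y\in\RR^m_{\geq0}$, is
\begin{equation}\label{eqn:dual_weighted}
\begin{aligned}
\text{Min.}\quad&\sum_X\lambda(X)\dim X+u^\top y\\
\text{s.t.}\quad&\sum_X\lambda(X)\dim(S_k\cap X)+y_k\geq c_k\quad(k\in[m]).
\end{aligned}
\end{equation}
Let $\tau^*_{c,u}$ denote the optimal value.
To separate a point $x\geq0$ from $\FP$, it suffices to minimize
\begin{equation}\label{eqn:f}
f_x(X):=\dim X-\sum_{k=1}^m x_k\dim(S_k\cap X)\qquad(X\in\Sub(\KK^n)).
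\end{equation}
We solve a more general problem.
Let $V=\KK^d$, and fix subspaces $X_-\subseteq X_+\subseteq V$.
A {\em cut} is a subspace $X$ with $X_-\subseteq X\subseteq X_+$.
For a $d\times d$ matrix $A$, let $\rho_A(X):=\dim\,(AX+X)/X$.
\begin{description}
\item[Minimum subspace cut problem:]
Given $d\times d$ matrices $A_1,\ldots,A_m$ and weights $w_1,\ldots,w_m\geq0$, find a cut $X$ that minimizes $F(X):=\sum_{k=1}^m w_k\rho_{A_k}(X)$.
\end{description}
If the $A_k$ are matrix units, then $F$ restricted to coordinate subspaces is the cut function of a directed graph.

\begin{Lem}\label{lem:reduction}
Minimizing $f_x$ is a minimum subspace cut problem with $d=3n$ and $m+1$ matrices, of weights $1,x_1,\ldots,x_m$.
\end{Lem}
\begin{proof}
Let $V:=\KK^n\oplus\KK^n\oplus\KK^n$, $X_-:=\KK^n\oplus0\oplus0$, and $X_+:=\KK^n\oplus\KK^n\oplus0$.
The cuts are the subspaces $\hat X=\KK^n\oplus X\oplus0$.
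Choose an $n\times n$ matrix $G_k$ with image $S_k$, and define
\[
A_0(v_1,v_2,v_3):=(0,0,v_2),\qquad A_k(v_1,v_2,v_3):=(0,G_kv_1,0)\quad(k\in[m]).
\]
Then $\rho_{A_0}(\hat X)=\dim X$ and $\rho_{A_k}(\hat X)=\dim S_k-\dim(S_k\cap X)$.
Hence $F(\hat X)-f_x(X)$ is constant.
\end{proof}

To describe residual networks, we extend $\rho$ to block matrices.
A {\em network} is a $q\times p$ block matrix $M=(M_{ij})$ with $d\times d$ blocks, and its {\em size} is $\max(p,q)$.
We view it as a linear map from $V^p=\KK^p\otimes V$ to $V^q=\KK^q\otimes V$.
Its {\em cut function} $\rho_M(X)$ is the rank of the induced map $X^p\to V^q/X^q$.
Equivalently,
\begin{equation}\label{eqn:bilinear}
\rho_M(X)=\text{the rank of $(a,b)\mapsto a^\top Mb$ on $(\KK^q\otimes X^\perp)\times(\KK^p\otimes X)$}.
\end{equation}
It follows that $\rho_{M^\top}(X^\perp)=\rho_M(X)$, and that $\rho_{M\oplus M'}=\rho_M+\rho_{M'}$ for block-diagonal sums.
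Also, $\rho_M(X)=0$ if and only if $X$ is invariant under every block of $M$.

For $\alpha\in\KK^q$ and $\beta\in\KK^p$, write $\hat\alpha:=\alpha\otimes I_d$, $\hat\beta:=\beta\otimes I_d$, and
\[
M[\alpha,\beta]:=\hat\alpha^\top M\hat\beta=\sum_{i,j}\alpha_i\beta_jM_{ij}.
\]
For subspaces $Q\subseteq\KK^q$ and $P\subseteq\KK^p$, let $M[Q,P]$ be the network with blocks $M[\alpha,\beta]$, where $\alpha$ and $\beta$ run over bases of $Q$ and $P$.
Its cut function is the rank of the form (\ref{eqn:bilinear}) on $(Q\otimes X^\perp)\times(P\otimes X)$.
If $Q$ and $P$ have codimension at most $h$, this restriction removes at most $h\dim X^\perp$ rows and $h\dim X$ columns.
Therefore
\begin{equation}\label{eqn:restriction}
\rho_M(X)-dh\leq\rho_{M[Q,P]}(X)\leq\rho_M(X).
\end{equation}
In computations we store $M[Q,P]$ together with the two bases.
If $M$ has size at most $N$, then imposing one more linear equation on $Q$ or $P$ is a single elimination step on block rows or block columns.
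It costs $O(d^2N^2)$ operations.

The next two lemmas give the basic operations on networks.
The first feeds outputs back into inputs.

\begin{Lem}\label{lem:feedback}
Let $Z\in\KK^{p\times q}$ and $T:=(Z\otimes I_d)M$.
If $I-T$ is nonsingular, then $M':=M(I-T)^{-1}$ satisfies $\rho_{M'}=\rho_M$.
\end{Lem}
\begin{proof}
We have $\rho_M(X)=p\dim X-\dim\{v\in X^p\mid Mv\in X^q\}$, and likewise for $M'$.
For $v\in V^p$, put $v':=v-Tv$, so that $M'v'=Mv$.
If this vector lies in $X^q$, then $Tv\in X^p$, and hence $v\in X^p$ if and only if $v'\in X^p$.
Thus $v\mapsto v'$ is an isomorphism between the two spaces whose dimensions are subtracted.
\end{proof}

The second is Wedderburn's rank reduction, with a pivot that is valid for all cuts at once.

\begin{Lem}\label{lem:pivot}
Let $a\in\KK^q\otimes X_+^\perp$ and $b\in\KK^p\otimes X_-$ satisfy $a^\top Mb=1$.
Then $M':=M-Mba^\top M$ satisfies $\rho_{M'}(X)=\rho_M(X)-1$ for every cut $X$.
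\end{Lem}
\begin{proof}
Let $K$ and $K'$ be the kernels of the maps $X^p\to V^q/X^q$ induced by $M$ and $M'$.
Since $X$ is a cut, $b\in X^p$ and $a^\top$ vanishes on $X^q$.
Hence $a^\top Mv=0$ for $v\in K$, which gives $K\subseteq K'$ and $b\notin K$.
Also $M'b=0$.
If $v\in K'$, then $v-(a^\top Mv)b\in K$.
Therefore $K'=K\oplus\langle b\rangle$.
\end{proof}

\subsection{Algorithm}

We begin with augmentation.
The idea is to find a path from $X_-$ to the outside of $X_+$ whose steps do not interfere with each other.

\begin{Lem}[Augmentation]\label{lem:augment}
Given a network $M$ of size at most $N$, we can find in $O(d^5N^2)$ operations one of the following:
\begin{itemize}
\item[(a)] a cut $X$ with $\rho_M(X)\leq d^4$;
\item[(b)] a network $M'$ of the same size with $\rho_{M'}(X)=\rho_M(X)-1$ for every cut $X$.
\end{itemize}
\end{Lem}
\begin{proof}
We maintain a cut $X$ with a basis, starting from $X=X_-$.
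In round $i=1,2,\ldots$, pairs $(\alpha_j,\beta_j)\in\KK^q\times\KK^p$ have been chosen for $j<i$.
Let
\[
Q_i:=\{\alpha\mid M[\alpha,\beta_j]=0\ (j<i)\},\qquad
P_i:=\{\beta\mid M[\alpha_j,\beta]=0\ (j<i)\}.
\]
Every completed round will increase $\dim X$, so $i-1\leq d$.
Thus $Q_i$ and $P_i$ have codimension at most $(i-1)d^2\leq d^3$.

If $X$ is invariant under all blocks of $M[Q_i,P_i]$, then $\rho_M(X)\leq d^4$ by (\ref{eqn:restriction}), and we output (a).
Otherwise, choose $(\alpha_i,\beta_i)\in Q_i\times P_i$ and a vector $v$ in the basis of $X$ such that $v_i:=M[\alpha_i,\beta_i]v\notin X$.
Call $v$ the parent of $v_i$.
If $v_i\in X_+$, add $v_i$ to the basis and go to the next round.

Suppose that $v_i\notin X_+$.
Choose $t\in X_+^\perp$ with $t^\top v_i=1$, and follow parents from $v_i$ back to a vector $s\in X_-$.
Keep only the pairs used on this path, and renumber them in order as $(\alpha_1,\beta_1),\ldots,(\alpha_\ell,\beta_\ell)$, where $\ell\leq d$.
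With $C_j:=M[\alpha_j,\beta_j]$, we have
\begin{equation}\label{eqn:path}
t^\top C_\ell\cdots C_1s=1,\qquad M[\alpha_j,\beta_{j'}]=0\quad(j\neq j').
\end{equation}
Let $Z:=\sum_{j=1}^{\ell-1}\beta_{j+1}\alpha_j^\top$, so that $T:=(Z\otimes I_d)M=\sum_{j=1}^{\ell-1}\hat\beta_{j+1}\hat\alpha_j^\top M$.
By (\ref{eqn:path}),
\[
T\hat\beta_j=\hat\beta_{j+1}C_j\quad(j<\ell),\qquad T\hat\beta_\ell=0.
\]
Hence $T^{\ell-1}\hat\beta_j=0$ for $j\geq2$, and so $T^\ell=0$.
By Lemma~\ref{lem:feedback}, the network $\bar M:=M(I+T+\cdots+T^{\ell-1})$ has the same cut function as $M$.
Moreover,
\[
\bar M[\alpha_\ell,\beta_1]=\sum_{j=1}^{\ell}M[\alpha_\ell,\beta_j]\,C_{j-1}\cdots C_1=C_\ell\cdots C_1.
\]
So Lemma~\ref{lem:pivot} applies to $\bar M$ with $a=\alpha_\ell\otimes t$ and $b=\beta_1\otimes s$, and gives (b).

The search imposes $O(d^3)$ equations, at a cost of $O(d^2N^2)$ each.
Each of its $O(d)$ invariance tests costs $O(d^3N^2)$.
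Each of the at most $d$ multiplications by $T$ costs $O(d^4N^2)$ when the displayed sum for $T$ is used.
\end{proof}

Next we show that a network can be replaced by a small one, for all subspaces $X$ simultaneously, if only cut values below a threshold matter.

\begin{Lem}[Compression]\label{lem:compress}
Given a network $M$ of size at most $N$ and an integer $r\geq1$, we can compute in $O(rd^6N^2)$ operations a network $M'$ of size at most $2rd^4$ such that
\begin{equation}\label{eqn:compress}
\min\{r,\rho_M(X)\}\leq\rho_{M'}(X)\leq\rho_M(X)\qquad(X\in\Sub(V)).
\end{equation}
\end{Lem}
\begin{proof}
The relation (\ref{eqn:compress}) is transitive and is preserved by transposition.
It therefore suffices to reduce the number of block rows, and then repeat the procedure on the transpose.

Let $Q_1:=\KK^q$.
For $i=1,\ldots,r$, let $\mathcal A_i$ be the span of the matrices $M[\alpha,\beta]$ with $\alpha\in Q_i$ and $\beta\in\KK^p$.
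Choose a set $E_i\subseteq Q_i\times\KK^p$ of at most $d^2$ pairs whose matrices form a basis of $\mathcal A_i$, and let
\[
Q_{i+1}:=\{\alpha'\in Q_i\mid M[\alpha',\beta]=0\text{ for all }(\alpha,\beta)\in E_i\}.
\]
Each round imposes at most $d^4$ equations.
Let $Q$ be spanned by a complement of $Q_r$ in $\KK^q$ and by the first components of all pairs in $E_1,\ldots,E_r$.
Then $\dim Q\leq(r-1)d^4+rd^2\leq2rd^4$.
Put $M':=M[Q,\KK^p]$.
The upper bound in (\ref{eqn:compress}) follows from (\ref{eqn:restriction}).

Suppose first that $X$ is invariant under $\mathcal A_r$.
Then the form (\ref{eqn:bilinear}) vanishes whenever $a\in Q_r\otimes X^\perp$.
Since $Q+Q_r=\KK^q$, we get $\rho_{M'}(X)=\rho_M(X)$.

Suppose next that $X$ is not invariant under $\mathcal A_r$.
Since $\mathcal A_i\supseteq\mathcal A_r$, for every $i\in[r]$ there are $(\alpha_i,\beta_i)\in E_i$, $v_i\in X$, and $t_i\in X^\perp$ with $t_i^\top M[\alpha_i,\beta_i]v_i\neq0$.
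For $i>j$, we have $\alpha_i\in Q_{j+1}$, and hence $M[\alpha_i,\beta_j]=0$.
So the $r\times r$ matrix
\[
\bigl((\alpha_i\otimes t_i)^\top M(\beta_j\otimes v_j)\bigr)_{i,j\in[r]}
\]
is triangular with nonzero diagonal.
As all $\alpha_i$ lie in $Q$, we get $\rho_{M'}(X)\geq r$.

Each $E_i$ is selected among the blocks of $M[Q_i,\KK^p]$ in $O(d^4N^2)$ operations.
Imposing the equations and forming $M'$ cost $O(rd^4\cdot d^2N^2)$ in total.
\end{proof}

Now let the weights $w_k$ be nonnegative integers, with maximum $w_{\max}$.
Define
\[
r:=2d^4+md,\qquad w'_k:=(d^4+1)w_k,
\]
and let $\kappa$ be the least positive integer with $w'_k<2^\kappa$ for all $k$.
Write $w'_k=\sum_{j=1}^\kappa b_{jk}2^{\kappa-j}$ with $b_{jk}\in\{0,1\}$.

\begin{description}
\item[Scaling algorithm for minimum subspace cut:]
\item[0:] $M_0\leftarrow$ the $d\times d$ zero matrix, $X_0\leftarrow X_-$.
\item[1:] For $j=1,2,\ldots,\kappa$, do
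\begin{description}
\item[1-1:] $M\leftarrow M_{j-1}\oplus M_{j-1}\oplus\bigoplus_{k:\,b_{jk}=1}A_k$.
\item[1-2:] Apply Lemma~\ref{lem:augment} to $M$. In case (b), replace $M$ by $M'$ and repeat this step. In case (a), let $X_j$ be the cut found.
\item[1-3:] $M_j\leftarrow$ the compression of $M$ with threshold $r$ (Lemma~\ref{lem:compress}).
\end{description}
\item[2:] Output $X_\kappa$.
\end{description}

\begin{Thm}\label{thm:cut}
Over any field, the scaling algorithm finds a minimum subspace cut in
\[
O\bigl(d^{17}(d^3+m)^3\log(2+dw_{\max})\bigr)
\]
operations.
For rational weights, the problem is solvable in strongly polynomial time under {\rm (A)}.
\end{Thm}
\begin{proof}
Let $\nu_j$ be the number of times case (b) occurs in phase $j$, and let $h_j:=\sum_kb_{jk}\rho_{A_k}$.
Then $0\leq h_j\leq md$.
Define $F_0:=0$, $\mu_0:=0$, and
\[
F_j:=2F_{j-1}+h_j,\qquad\mu_j:=2\mu_{j-1}+\nu_j.
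\]
Thus $F_\kappa=(d^4+1)F$.
We prove by induction on $j$ that $\rho_{M_j}(X_j)\leq d^4$ and that
\begin{equation}\label{eqn:invariant}
\min\{r,F_j(X)-\mu_j\}\leq\rho_{M_j}(X)\leq F_j(X)-\mu_j\qquad\text{for every cut }X.
\end{equation}
Both statements hold for $j=0$.

After step {\bf 1-1} of phase $j$, the value of the cut $X_{j-1}$ is at most $2d^4+md=r$.
Each augmentation lowers this value by one, and it stays nonnegative.
Hence step {\bf 1-2} terminates with $\nu_j\leq r$.
At that point the cut function of $M$, restricted to cuts, is
\[
g:=2\rho_{M_{j-1}}+h_j-\nu_j\leq F_j-\mu_j.
\]
If $\rho_{M_{j-1}}(X)<r$, then the induction hypothesis forces $\rho_{M_{j-1}}(X)=F_{j-1}(X)-\mu_{j-1}$, and so $g(X)=F_j(X)-\mu_j$.
Otherwise $g(X)\geq2r-\nu_j\geq r$.
Hence (\ref{eqn:invariant}) holds with $g$ in place of $\rho_{M_j}$.
Also $g(X_j)\leq d^4$.
By (\ref{eqn:compress}), both properties pass to $\rho_{M_j}$, which completes the induction.

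Since $\rho_{M_\kappa}\geq0$, (\ref{eqn:invariant}) gives $F_\kappa(X)\geq\mu_\kappa$ for every cut $X$.
Since $\rho_{M_\kappa}(X_\kappa)\leq d^4<r$, it also gives $F_\kappa(X_\kappa)\leq\mu_\kappa+d^4$.
Therefore
\[
F(X_\kappa)-F(X)\leq\frac{d^4}{d^4+1}<1 .
\]
As $F$ is integer-valued, $X_\kappa$ is optimal.

All networks have size at most $N:=4rd^4+m=O(rd^4)$.
A phase uses Lemma~\ref{lem:augment} at most $r+1$ times and Lemma~\ref{lem:compress} once.
It thus costs $O(rd^6N^2)=O(d^{17}(d^3+m)^3)$ operations.

For the last statement, note that $F(X)-F(Y)=z^\top w$ for an integer vector $z$ that is independent of $w$ and satisfies $\|z\|_1\leq md$.
So we may first replace $w$ by the vector $\tilde w\geq0$ of Theorem~\ref{thm:FT} with $R=md$.
\end{proof}

\paragraph{Solving the LPs exactly.}
Lemma~\ref{lem:reduction} and Theorem~\ref{thm:cut} give a separation oracle for $\FP$.
It returns each violated inequality together with a subspace that defines it.
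The rest follows the scheme of Frank and Tardos~\cite{FT}.

\begin{Thm}\label{thm:main_cu}
In strongly polynomial time under {\rm (A)}, we can compute $\tau^*_{c,u}$, an optimal solution $x$ of (\ref{eqn:weighted}), and an optimal solution $(\lambda,y)$ of (\ref{eqn:dual_weighted}) such that $\supp\lambda$ is a flag.
\end{Thm}
\begin{proof}
Each constraint of (\ref{eqn:weighted}) has the form $a^\top x\leq b$, where $a\in\{-1,0,\ldots,n\}^m$ and $b$ is one of $0,\ldots,n,u_1,\ldots,u_m$.
A {\em basis} is a subsystem $Bx\leq b_B$ with $B$ a nonsingular $m\times m$ matrix.
It is {\em optimal} if $c^\top B^{-1}\geq0$ and $b-a^\top B^{-1}b_B\geq0$ for every constraint.
After multiplication by $|\det B|$, these conditions take the forms $z^\top c\geq0$ and $z^\top(1,u)\geq0$.
By Cramer's rule, the vectors $z$ are integral, are independent of $c$ and $u$, and satisfy $\|z\|_1\leq R:=(m+1)!\,n^{m+1}$.

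Apply Theorem~\ref{thm:FT} to $c$ and to $(1,u)$, obtaining $\tilde c$ and $(\tilde u_0,\tilde u)$.
With $H:=R+1$, let
\[
u':=\tilde u/\tilde u_0,\qquad c':=H^m\tilde c+(1,H,\ldots,H^{m-1}).
\]
For a nonzero integer vector $z$ with $\|z\|_1\leq R$, the number $\sum_kz_kH^{k-1}$ is nonzero and has absolute value less than $H^m$.
Hence $z^\top c'\neq0$, and $z^\top c'>0$ implies $z^\top c\geq0$.
Consequently, $c'^\top B^{-1}$ has no zero entry for any basis, and a basis optimal for $(c',u')$ is optimal for $(c,u)$.

The bit-length of $(c',u')$ is polynomial in $n$ and $m$.
Solve the LP for $(c',u')$ by Theorem~\ref{thm:GLS}, and extend the support of the dual solution to a basis by adding nonnegativity constraints.
The dual solution is then $c'^\top B^{-1}$.
It has no zero entry, so by complementary slackness this basis is optimal.
Now $B^{-1}b_B$ and $c^\top B^{-1}$, computed with the original $u$ and $c$, give optimal solutions of (\ref{eqn:weighted}) and (\ref{eqn:dual_weighted}).
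Finally apply Lemma~\ref{lem:uncross}.
\end{proof}

For Theorem~\ref{thm:main}, take $c=u=\one$.
Add $y_k/\dim S_k$ to $\lambda(S_k)$ for each $k$, and set $y$ to zero.
This preserves feasibility and the objective value.
One more application of Lemma~\ref{lem:uncross} restores the flag support.

\section{Applications}\label{sec:application}

\subsection{Semistability of quiver representations}

A {\em representation} of a quiver (a directed multigraph) assigns a vector space $V_i$ to each vertex $i$ and a linear map $\phi_a:V_i\to V_j$ to each arc $a$ from $i$ to $j$.
We assume that all $V_i$ are nonzero, and identify $\bigoplus_iV_i$ with $\KK^n$.
A {\em subrepresentation} is a subspace $X=\bigoplus_iX_i$, with $X_i\subseteq V_i$, such that $\phi_aX_i\subseteq X_j$ for every arc $a$ from $i$ to $j$.
For integer weights $\theta_i$, let $\theta(X):=\sum_i\theta_i\dim X_i$.
The representation is {\em $\theta$-semistable}~\cite{King} if $\theta(\KK^n)=0$ and $\theta(X)\leq0$ for every subrepresentation $X$.

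For acyclic quivers, Iwamasa, Oki, and Soma~\cite{IOS} maximize $\theta(X)$ in time polynomial in the input size and $\max_i|\theta_i|$.
They decide semistability in strongly polynomial time when all $\phi_a$ have rank one.
The following lemma reduces the general problem to minimizing (\ref{eqn:f}).

\begin{Lem}\label{lem:quiver}
Given a representation of a loopless quiver and a weight $\theta$, we can construct in strongly polynomial time subspaces $S_1,\ldots,S_m$ of $\KK^n$, a rational vector $u\in(0,1]^m$, and an integer $\gamma>0$ with the following property.
If $X$ is a subrepresentation, then $\gamma f_u(X)=-\theta(X)$.
Otherwise $f_u(X)>0$.
\end{Lem}
\begin{proof}
Let $e_i$ be the projection onto $V_i$, and extend each $\phi_a$ by zero to $\KK^n$.
Let $\mathcal E$ be the list of all $e_i$ and of all $e_i+\phi_a$ with $a$ leaving $i$.
These maps are idempotent, because there are no loops.
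The subrepresentations are exactly their common invariant subspaces.
For an idempotent $e$, the integer
\[
\delta_e(X):=\dim X-\dim(X\cap\image e)-\dim(X\cap\ker e)
\]
is nonnegative, and it vanishes if and only if $eX\subseteq X$.

Put $\Theta:=1+\max_i|\theta_i|$, $C:=\Theta n+1$, and $\gamma:=C|\mathcal E|+\Theta$.
Take the subspaces $\image e$ and $\ker e$ $(e\in\mathcal E)$ with weight $C/\gamma$, and the subspaces $V_i$ with weight $(\theta_i+\Theta)/\gamma$, omitting zero subspaces.
Then
\[
\gamma f_u(X)=C\sum_{e\in\mathcal E}\delta_e(X)+\Theta\dim X-\sum_i(\theta_i+\Theta)\dim(X\cap V_i).
\]
For a subrepresentation this equals $-\theta(X)$.
For any other $X$ it is at least $C-\Theta n>0$, since $\sum_i\dim(X\cap V_i)\leq\dim X$.
\end{proof}

A loop at $i$ can be redirected to a copy of $V_i$ of weight zero, joined to $V_i$ by identity maps in both directions.
Since $f_u(\{0\})=0$, every minimizer of $f_u$ is a subrepresentation.
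So Theorem~\ref{thm:cut} gives:
\begin{Thm}\label{thm:quiver}
For any quiver and any field, we can find a subrepresentation of maximum weight, and decide $\theta$-semistability, in strongly polynomial time under {\rm (A)}.
\end{Thm}

\subsection{Brascamp--Lieb polytopes}

Let $B_k:\RR^n\to\RR^{r_k}$ $(k\in[m])$ be surjective linear maps.
Their BL-polytope $\BLP$ is the set of $u\in\RR^m_{\geq0}$ for which there is a finite constant $C$ such that
\[
\int_{\RR^n}\prod_{k=1}^mg_k(B_kv)^{u_k}\,{\rm d}v\leq C\prod_{k=1}^m\Bigl(\int_{\RR^{r_k}}g_k\Bigr)^{u_k}
\]
for all nonnegative measurable functions $g_k$.
By Bennett, Carbery, Christ, and Tao~\cite{BCCT}, this holds if and only if $\sum_ku_kr_k=n$ and $\sum_ku_k\dim B_kY\geq\dim Y$ for every subspace $Y$.
Let $S_k$ be the row space of $B_k$.
Then $\dim B_kY=r_k-\dim(S_k\cap Y^\perp)$, and so, as observed in \cite{FSG,Hirai},
\begin{equation}\label{eqn:BLP}
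\BLP=\Bigl\{u\in\FP\Bigm|\sum_{k=1}^mu_k\dim S_k=n\Bigr\}.
\end{equation}
Over other fields we take (\ref{eqn:BLP}) as the definition.

\begin{Thm}\label{thm:BL}
Under {\rm (A)}, the following are solvable in strongly polynomial time:
\begin{itemize}
\item[(1)] deciding whether a rational vector belongs to $\BLP$, and finding a violated constraint if it does not;
\item[(2)] deciding whether $\BLP$ is nonempty, and maximizing a rational linear function over it.
\end{itemize}
\end{Thm}
\begin{proof}
(1). Check nonnegativity and the equation in (\ref{eqn:BLP}), and minimize $f_u$.

(2). Let $s:=(\dim S_k)_{k\in[m]}$.
Then $\BLP\neq\emptyset$ if and only if $\tau^*_{s,\one}=n$.
By Cramer's rule, a vertex $x$ of $\FP$ outside $\BLP$ has $s^\top x\leq n-1/(m!\,n^m)$.
Since $\FP\subseteq[0,1]^m$, we can maximize $c^\top x$ over a nonempty $\BLP$ by applying Theorem~\ref{thm:main_cu} with the weight $c+(1+m!\,n^m\|c\|_1)s$.
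\end{proof}

For comparison, \cite{Hirai} solves $\epsilon$-approximate membership in $O(n^7m^3\epsilon^{-2})$ time and nonemptiness in $O(n^{2n+7}m^3)$ time.

\section{Relation to identity testing}\label{sec:identity}

In this section $\KK=\QQ$, and we prove Theorem~\ref{thm:bit}.
A {\em straight-line program} of length $\ell$ defines integers $a_0=1,a_1,\ldots,a_\ell$ by instructions $a_i=a_j\circ a_k$, where $j,k<i$ and $\circ\in\{+,-,\times\}$.
EquSLP asks whether $a_\ell=0$.

On rational input, our algorithms run identically over $\QQ$ and over $\RR$.
Hence the rational polytopes $\FP$ and $\BLP$ are the same for both fields.

\subsection{Upper bounds}

Assume that the given bases of the $S_k$ are integral.
Consider any algorithm from Theorem~\ref{thm:main_cu} or~\ref{thm:BL}, preceded by a check that each given basis is linearly independent.
Represent each element of $\KK$ by a numerator and a denominator, both computed by one growing straight-line program.
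A field operation adds $O(1)$ instructions.
An equality test adds $O(1)$ instructions and makes one query to EquSLP.
This reduces the three problems in Theorem~\ref{thm:bit}~(2) to EquSLP.

For Theorem~\ref{thm:bit}~(1) we compute modulo a random prime, following Sch\"onhage~\cite{Schoenhage}.
Let $T$ be a polynomial bound on the length of the above program, including the instructions that build the input.
Its values have absolute value at most $2^{2^T}$, so at most $T2^T$ primes divide one of its nonzero values.
For every other prime $p$, the run over $\FF_p$ on the reduced input takes the same branches as the run over $\QQ$.
It therefore returns the same numerical data and the same answers.
A random prime below $2^{3T}$ has this property with probability $1-2^{-\Omega(T)}$, and the run over $\FF_p$ has polynomial bit complexity.

It remains to make the error one-sided for membership and nonemptiness.
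We reject if no prime is found or if some basis becomes dependent modulo $p$.
For $X\in\Sub(\QQ^n)$, let $\bar X\subseteq\FF_p^n$ be the image of $X\cap\ZZ^n$.
This lattice is a direct summand of $\ZZ^n$, so $\dim\bar X=\dim X$.
In particular, the reduced basis of $S_k$ spans $\bar S_k$.
Since $\overline{S_k\cap X}\subseteq\bar S_k\cap\bar X$, the inequality for $\bar X$ over $\FF_p$ implies the inequality for $X$ over $\QQ$.
Thus $\BLP(\bar S_1,\ldots,\bar S_m)\subseteq\BLP(S_1,\ldots,S_m)$, and a no-instance is never accepted.
This proves Theorem~\ref{thm:bit}~(1).

\subsection{Lower bounds}

Sums and intersections of subspaces can simulate arithmetic, an idea that goes back to von Staudt.
We use geometrically decreasing weights to force an optimal subrepresentation to carry out such a computation.

\begin{Lem}\label{lem:SLP}
From a straight-line program, we can construct in polynomial time subspaces $S_1,\ldots,S_m$ of $\QQ^n$ and a rational $u\in(0,1]^m$ with $\sum_ku_k\dim S_k=n$, such that:
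\begin{itemize}
\item[(1)] $u\in\BLP$ if and only if $a_\ell\neq0$;
\item[(2)] there are coordinate planes $W_0,\ldots,W_\ell$ such that $f_u(X)<0$ implies $X\cap W_i=\langle(1,a_i)\rangle$ for all $i$.
\end{itemize}
\end{Lem}
\begin{proof}
We build a quiver representation, naming the vertices by their spaces.
In order, they are
\[
U_0,W_0,U_1,W_1,\ldots,U_\ell,W_\ell,U_{\ell+1},
\]
where $W_i=\QQ^2$, $U_0=U_{\ell+1}=\QQ$, and $U_i=\QQ^3$ for $i\in[\ell]$.
There is an arc $U_0\to W_0$ with $z\mapsto(z,z)$, and an arc $U_{\ell+1}\to W_\ell$ with $z\mapsto(z,0)$.
Each instruction $a_i=a_j\circ a_k$ gives three arcs, which send $(x,y,z)\in U_i$ to the following vectors:
\[
\begin{array}{c|ccc}
 & \text{in }W_j & \text{in }W_k & \text{in }W_i\\ \hline
a_i=a_j\pm a_k & (x,y) & (x,z) & (x,y\pm z)\\
a_i=a_j\times a_k & (x,y) & (y,z) & (x,z)
\end{array}
\]
The weights of the vertices, in the above order, are $(-4)^{2\ell+2},(-4)^{2\ell+1},\ldots,-4,1$.
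So each $U_i$ has positive weight and each $W_i$ has negative weight.

Define a subrepresentation $X^*$ in the same order.
Its component in $U_i$ is the largest subspace that the arcs from $U_i$ to the $W_j$ with $j<i$ map into the components already chosen.
Its component in $W_i$ is the image of its component in $U_i$.
By induction, for $i\leq\ell$, the component in $U_i$ is a line and the component in $W_i$ is $\langle(1,a_i)\rangle$.
Indeed, for $i\geq1$ the former is spanned by $(1,a_j,a_k)$ in the first row of the table, and by $(1,a_j,a_ja_k)$ in the second.
The component in $U_{\ell+1}$ is nonzero if and only if $a_\ell=0$.
Let $\mu$ be the sum of all weights but the last.
Then $X^*$ has weight $\mu$ if $a_\ell\neq0$, and weight $\mu+1$ if $a_\ell=0$.

Let $X\neq X^*$ be a subrepresentation, and consider the first vertex at which the two differ.
The component of $X$ is strictly smaller if this vertex is some $U_i$, and strictly larger if it is some $W_i$.
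If the vertex has weight $\pm4^h$, then $X$ loses at least $4^h$ there.
It gains at most $3(4^{h-1}+\cdots+1)<4^h$ at later vertices.
Hence $X^*$ is the unique subrepresentation of maximum weight.

Now add two vertices $\sigma$ and $\omega$ with space $\QQ$.
For each coordinate of each old vertex, add an arc from $\sigma$ onto that coordinate axis, and an arc to $\omega$ given by that coordinate function.
The subrepresentations are now the zero space, the whole space, and the direct sums of an old subrepresentation with the line at $\omega$.
Give $\omega$ the weight $-\mu$, and choose the weight of $\sigma$ so that the whole space has weight zero.
If $a_\ell\neq0$, no subrepresentation has positive weight.
If $a_\ell=0$, the one obtained from $X^*$ is the only one that does.
Lemma~\ref{lem:quiver} finishes the proof.
\end{proof}

Next we encode the vector $u$ in the subspaces themselves.

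\begin{Lem}\label{lem:unweighted}
Let $S_1,\ldots,S_m\subseteq\QQ^n$ and a rational $u\in(0,1]^m$ satisfy $\sum_ku_k\dim S_k=n$.
We can construct in polynomial time subspaces $S'_1,\ldots,S'_{m'}$ of a space $\QQ^{n'}=\QQ^n\oplus\QQ^E$, all of the same dimension $D$, such that:
\begin{itemize}
\item[(1)] $\BLP(S'_1,\ldots,S'_{m'})\neq\emptyset$ if and only if $u\in\BLP(S_1,\ldots,S_m)$;
\item[(2)] every feasible solution of (\ref{eqn:hitting}) for the $S'_k$ with value less than $n'/D$ has in its support a subspace $X$ with $f_u(X\cap\QQ^n)<0$.
\end{itemize}
\end{Lem}
\begin{proof}
We first construct a system of equations in $x_1,\ldots,x_m$ and auxiliary variables, each equation saying that a sum of distinct variables is $1$.
The system will have a nonnegative solution, and every solution will satisfy $x_k=u_k$ $(k\in[m])$.
With a new variable $z$, the equations $a+b+z=1$ and $c+z=1$ express $c=a+b$.
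Omitting $b$, they express $c=a$.
Write $u_k=N_k/N$ with a common denominator $N$.
Starting from a variable $\eta$, copying and adding along binary expansions produce variables equal to $N\eta$ and $N_k\eta$.
Only multiples $j\eta$ with $1\leq j\leq N$ occur in this process, so all the slack variables $z$ are nonnegative when $\eta=1/N$.
Finally impose $N\eta=1$ and $x_k=N_k\eta$.

Write the system as
\begin{equation}\label{eqn:partition}
\sum_kx_k\one_{J_k}=\one_E,
\end{equation}
where $E$ is the set of equations and $J_k$ is the nonempty set of those containing $x_k$.
Let $S_k:=\{0\}$ for $k>m$, and $S'_k:=S_k\oplus\QQ^{J_k}$.

To equalize the dimensions $d_k:=\dim S'_k$, let $D:=1+\max_kd_k$.
For each current index $k$, add to $E$ two new disjoint sets: a set $F_k$ of size $D-d_k$ and a cyclically ordered set $G_k$ of size $D$.
Add $F_k$ to $J_k$.
Introduce a new variable with set $G_k$, and a new variable with set $F_k\cup I$ for each of the $D$ cyclic intervals $I\subseteq G_k$ of length $d_k$.
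A nonnegative solution extends, by giving the former the value $1-(1-x_k)d_k/D$ and each of the latter the value $(1-x_k)/D$.
The old equations are unchanged, and now all $S'_k$ have dimension $D$.

Let $x^\circ$ be a nonnegative solution of the final system (\ref{eqn:partition}).
Then $D\sum_kx^\circ_k=n+|E|=n'$.
Let $f'$ denote the function (\ref{eqn:f}) for the $S'_k$.
We claim that
\begin{equation}\label{eqn:compare}
f'_{x^\circ}(X)\geq f_u(X\cap\QQ^n)\qquad(X\in\Sub(\QQ^{n'})).
\end{equation}
Let $Y$ be the projection of $X$ to $\QQ^E$.
Choose $I\subseteq E$ with $|I|=\dim Y$ such that the projection to $\QQ^I$ is injective on $Y$.
Then
\[
\dim(S'_k\cap X)\leq\dim(S_k\cap X)+\dim(\QQ^{J_k}\cap Y)\leq\dim(S_k\cap X)+|J_k\cap I|.
\]
Since $\sum_kx^\circ_k|J_k\cap I|=|I|=\dim X-\dim(X\cap\QQ^n)$, the claim follows.

(1). If $u\in\BLP(S_1,\ldots,S_m)$, then $x^\circ$ lies in the new BL-polytope by (\ref{eqn:compare}).
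Conversely, let $x$ lie in the new BL-polytope.
The inequalities for $\QQ^n$ and for the coordinate axes of $\QQ^E$ add up to the inequality for $\QQ^{n'}$, which is tight.
So $x$ satisfies (\ref{eqn:partition}), and $x_k=u_k$ for $k\in[m]$.
The inequalities for the subspaces of $\QQ^n$ then show that $u\in\BLP(S_1,\ldots,S_m)$.

(2). Let $\lambda$ be feasible, and suppose that $f_u(X\cap\QQ^n)\geq0$ on its support.
By (\ref{eqn:compare}),
\[
\sum_X\lambda(X)\dim X\geq\sum_kx^\circ_k\sum_X\lambda(X)\dim(S'_k\cap X)\geq\sum_kx^\circ_k=n'/D.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bit}~(2) and (3)]
Lemma~\ref{lem:SLP} reduces the complement of EquSLP to membership, and Lemma~\ref{lem:unweighted} reduces it further to nonemptiness.
The subspaces $S'_k$ all have dimension $D$.
So their fractional packing number satisfies $\tau^*\leq n'/D$, with equality exactly when their BL-polytope is nonempty.
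Together with the upper bounds, this proves (2).

For (3), take the program $a_1=a_0+a_0$, $a_i=a_{i-1}\times a_{i-1}$ $(2\leq i<\ell)$, and $a_\ell=a_{\ell-1}-a_{\ell-1}$.
Then $\tau^*<n'/D$.
By the two lemmas, the support of every optimal $\lambda$ contains a subspace $X$ with
\[
X\cap W_{\ell-1}=\bigl\langle(1,2^{2^{\ell-2}})\bigr\rangle.
\]
Gaussian elimination computes this vector from any basis of $X$ in time polynomial in the bit-length of the basis.
That bit-length is therefore $2^{\Omega(\ell)}$.
\end{proof}

In these instances, $n'/D-\tau^*$ is a positive rational number of bit-length polynomial in $\ell$.
So the same lower bound holds for all $\epsilon$-optimal solutions, for some $\epsilon=2^{-\ell^{O(1)}}$.
Hence, in the Turing model over $\QQ$, no algorithm that outputs explicit bases can approximate (\ref{eqn:hitting}) in time polynomial in the input size and $\log(1/\epsilon)$.

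\begin{thebibliography}{99}

\bibitem{ABKM}
E.~Allender, P.~B\"urgisser, J.~Kjeldgaard-Pedersen, and P.~B. Miltersen.
On the complexity of numerical analysis.
{\em SIAM J. Comput.}, 38:1987--2006, 2009.

\bibitem{BCCT}
J.~Bennett, A.~Carbery, M.~Christ, and T.~Tao.
The Brascamp--Lieb inequalities: finiteness, structure and extremals.
{\em Geom. Funct. Anal.}, 17:1343--1415, 2008.

\bibitem{CLV}
S.~Chang, D.~C. Llewellyn, and J.~H. Vande Vate.
Matching 2-lattice polyhedra: finding a maximum vector.
{\em Discrete Math.}, 237:29--61, 2001.

\bibitem{DSW}
M.~L. Do\u{g}an, K.~Sakabe, and M.~Walter.
Convex optimization on moment polytopes: Hadamard mirror descent and efficient algorithms for quantum functionals and other tensor parameters.
arXiv:2609.06633, 2026.

\bibitem{FT}
A.~Frank and \'E.~Tardos.
An application of simultaneous diophantine approximation in combinatorial optimization.
{\em Combinatorica}, 7:49--65, 1987.

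\bibitem{FSG}
C.~Franks, T.~Soma, and M.~X. Goemans.
Shrunk subspaces via operator Sinkhorn iteration.
In {\em Proc. SODA}, 2023. arXiv:2207.08311.

\bibitem{Gabow}
H.~N. Gabow.
Scaling algorithms for network problems.
{\em J. Comput. System Sci.}, 31:148--168, 1985.

\bibitem{GGOW}
A.~Garg, L.~Gurvits, R.~Oliveira, and A.~Wigderson.
Algorithmic and optimization aspects of Brascamp--Lieb inequalities, via operator scaling.
{\em Geom. Funct. Anal.}, 28:100--145, 2018.

\bibitem{GLS}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
{\em Geometric Algorithms and Combinatorial Optimization}.
Springer, 1988.

\bibitem{HamadaHirai}
M.~Hamada and H.~Hirai.
Maximum vanishing subspace problem, CAT(0)-space relaxation, and block-triangularization of partitioned matrix.
arXiv:1705.02060, 2017.

\bibitem{Hirai}
H.~Hirai.
Horospherically convex optimization for fractional subspace packing and its applications.
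arXiv:2608.13972, 2026.

\bibitem{HIOS}
H.~Hirai, Y.~Iwamasa, T.~Oki, and T.~Soma.
Algebraic combinatorial optimization on the degree of determinants of noncommutative symbolic matrices.
{\em Math. Program.}, 2025.

\bibitem{IQS}
G.~Ivanyos, Y.~Qiao, and K.~V. Subrahmanyam.
Constructive non-commutative rank computation is in deterministic polynomial time.
{\em Comput. Complexity}, 27:561--593, 2018.

\bibitem{IOS}
Y.~Iwamasa, T.~Oki, and T.~Soma.
Algorithmic aspects of semistability of quiver representations.
In {\em Proc. ICALP}, 2025. arXiv:2407.06493.

\bibitem{KI}
V.~Kabanets and R.~Impagliazzo.
Derandomizing polynomial identity tests means proving circuit lower bounds.
{\em Comput. Complexity}, 13:1--46, 2004.

\bibitem{King}
A.~D. King.
Moduli of representations of finite dimensional algebras.
{\em Quart. J. Math.}, 45:515--530, 1994.

\bibitem{KM}
R.~Koetter and M.~M\'edard.
An algebraic approach to network coding.
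{\em IEEE/ACM Trans. Netw.}, 11:782--795, 2003.

\bibitem{Lovasz}
L.~Lov\'asz.
Submodular functions and convexity.
In {\em Mathematical Programming: The State of the Art}, pages 235--257. Springer, 1983.

\bibitem{NI}
H.~Nagamochi and T.~Ibaraki.
A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph.
{\em Algorithmica}, 7:583--596, 1992.

\bibitem{Schoenhage}
A.~Sch\"onhage.
On the power of random access machines.
In {\em Proc. ICALP}, pages 520--529, 1979.

\bibitem{VandeVate}
J.~H. Vande Vate.
Fractional matroid matchings.
{\em J. Combin. Theory Ser. B}, 55:133--145, 1992.

\bibitem{ModularSFM}
{\em A polynomial time algorithm for minimizing submodular functions on modular lattices}.
Preprint, arXiv:2612.47210.

\end{thebibliography}

\end{document}
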